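\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\dip}{\upsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\inds}{\mathcal{I}}
\newcommand{\To}{\mathcal{T}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\mean}[1]{\langle #1\rangle}

\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\theenumi}{\roman{enumi}}
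\numberwithin{equation}{section}

\begin{document}

\title[Periodic conservative Camassa--Holm flow]{The inverse spectral problem and almost periodicity for the periodic conservative Camassa--Holm flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the periodic inverse spectral problem for the conservative Camassa--Holm flow on its entire phase space.
Every isospectral set is a torus of finite or infinite dimension, on which the flow is linear in explicit angle variables.
In particular, all spatially periodic conservative solutions are almost periodic in time.
\end{abstract}

\maketitle

\section{Introduction}

The Camassa--Holm equation
\begin{equation}\label{eqnCH}
 u_t-u_{xxt}=2u_xu_{xx}-3uu_x+uu_{xxx}
\end{equation}
is a model for shallow water waves \cite{CH} that is formally integrable and nevertheless has smooth solutions which break in finite time \cite{CE}.
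Solutions can be continued past breaking without loss of energy if one keeps track of the energy distribution as a measure.
These \emph{conservative solutions} were constructed in \cite{BC} on the line, in \cite{HR} on the circle, and in \cite{GHR} for the periodic two-component system.
For a fixed period $\ell>0$, they take values in the following set.

\begin{definition}
A pair $(u,\mu)$ belongs to $\D$ if $u\in H^1_{\mathrm{loc}}(\R)$ is real and $\ell$-periodic, $\mu$ is an $\ell$-periodic Borel measure on $\R$, and the measure
$\dip=\mu-(u^2+u'^2)\,dx$ is non-negative.
\end{definition}

Convergence in $\D$ means uniform convergence of the functions and weak$^\ast$ convergence of the measures on $\R/\ell\Z$.
The subsets on which $\mu([0,\ell))$ does not exceed a given constant are compact and metrizable.
With $\omega=u-u''$, the spectral problem attached to a pair in $\D$ is
\begin{equation}\label{eqnSP}
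 -f''+\frac14 f=z\,\omega f+z^2\dip f .
\end{equation}

Periodic inverse problems for \eqref{eqnSP} with $\dip=0$ and a sufficiently smooth positive $\omega$ were treated in \cite{BKK,Co1,Ko}.
The motion of smooth solutions on isospectral sets was studied by Constantin and McKean \cite{CM}; see \cite{Co2} for quasi-periodicity of finite gap solutions and \cite{BSS} for periodic peakons.
The work closest to the present one is that of Eckhardt and Kostenko \cite{EK}.
They solved the periodic inverse problem for multi-peakons, that is, when $\omega$ and $\dip$ have discrete support, and found that the isospectral sets are finite dimensional tori.
Together with Nicolussi \cite{EKN}, they later developed the direct theory on all of $\D$.

This article settles the inverse problem on all of $\D$ and then integrates the flow there.
We show that a real entire function $\Delta$ is a Floquet discriminant if and only if $\Delta(0)=\cosh(\ell/2)$ and $\Delta^2-1$ has only real zeros.
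The Dirichlet divisors map the isospectral set of $\Delta$ homeomorphically onto a product of circles, one for each open gap (Theorem~\ref{thmIP}).
For polynomial $\Delta$, this contains the main theorem of \cite{EK}.
We then construct an Abel map which is a homeomorphism for every $\Delta$ (Theorem~\ref{thmAbel}) and which turns the conservative flow into a linear one (Theorem~\ref{thmFlow}).
Hence every periodic conservative solution is almost periodic in time, in $H^s$ for all $s<1$ and in the sense of Stepanov in $H^1$ (Corollary~\ref{corAP}).
There is no assumption on the sign, smoothness or size of the data, and wave breaking is allowed.
For the Korteweg--de Vries equation, results of this kind go back to McKean and Trubowitz \cite{MT}.

The inverse problem is solved by combining the use of Dirichlet divisors in \cite{EK} with de Branges' theorem on canonical systems.
The main difficulty is the injectivity of the Abel map.
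Infinite gap Abel maps built from harmonic measures are due to Sodin and Yuditskii \cite{SY}, and were extended to canonical systems by Bessonov, Luki\'c and Yuditskii \cite{BLY}.
That theory assumes the Widom condition and the direct Cauchy theorem, and injectivity can fail without the latter \cite{VY}.
We assume neither.
Instead, we subtract from each Green's function a multiple of the Lyapunov exponent, so that it vanishes at $z=0$.
This makes all series converge and produces the right angle variables.
Injectivity is then reduced to a statement about two entire functions that cannot be large at the same point, an idea taken from the proof of de Branges' ordering theorem \cite{dB}.

Sections~\ref{secFl} and~\ref{secDir} contain the direct theory we need, and Section~\ref{secIP} solves the inverse problem.
The estimates for Green's functions in Section~\ref{secG} are applied to the Abel map in Section~\ref{secAbel} and to the flow in Section~\ref{secFlow}.

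\subsection*{Notation}
A dot denotes the derivative with respect to $z$, and $y_\#$ the push-forward of measures by a map $y$.
A function $w$ is \emph{symmetric} if $w(z^\ast)=w(z)$.
We write $D_r$ for the open disc of radius $r$ about zero and set
\[
 \mean{w}_r=\frac1{r^2}\iint_{D_r}|w|\,dA,
\]
where $dA$ is area measure.
By a \emph{sector} we mean a set $\{|\im z|\ge\delta|z|\}$ with $\delta>0$.
A Herglotz--Nevanlinna function $m\not\equiv0$ satisfies $|m(z)|^{\pm1}\le C(1+|z|^2)/|\im z|$, so that
\begin{equation}\label{eqnHerg}
 \mean{\log|m|}_r=O(\log r),\qquad r\to\infty.
\end{equation}

\section{Floquet theory}\label{secFl}

Let $(u,\mu)\in\D$. We first recall some facts from \cite[Sections~2--4]{EKN}.
A distributional solution $f\in H^1_{\mathrm{loc}}(\R)$ of \eqref{eqnSP} has a left-continuous quasi-derivative $f^{[1]}=f'-zu'f$ with
\begin{equation}\label{eqnQD}
 df^{[1]}=\bigl(\tfrac14f-zuf-zu'f'\bigr)dx-z^2f\,d\dip .
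\end{equation}
Let $c(z,\cdot)$ and $s(z,\cdot)$ be the solutions for which $(f(0),f^{[1]}(0))$ equals $(1,0)$ and $(0,1)$ respectively.
The \emph{Floquet discriminant} $\Delta(z)=\frac12(c(z,\ell)+s^{[1]}(z,\ell))$ is a real entire function that does not change when the pair is translated.
All zeros of $\Delta^2-1$ are real, $\Delta(0)=\cosh(\ell/2)$ and
\begin{equation}\label{eqnTrace}
\begin{split}
 \dot\Delta(0)&=-\sinh(\ell/2)\int_0^\ell u\,dx,\\
 \ddot\Delta(0)&=\cosh(\ell/2)\Bigl(\int_0^\ell u\,dx\Bigr)^2-2\sinh(\ell/2)\,\mu([0,\ell)).
\end{split}
\end{equation}
In particular, $\Delta$ determines $\mu([0,\ell))$ and is constant only for the zero pair.

\begin{definition}
A real entire function $\Delta$ is \emph{admissible} if $\Delta(0)=\cosh(\ell/2)$ and all zeros of $\Delta^2-1$ are real.
We denote by $\Iso(\Delta)$ the set of pairs in $\D$ with Floquet discriminant $\Delta$.
\end{definition}

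Let $\Delta$ be admissible and not constant.
By a theorem of Marchenko and Ostrovskii (\cite{MO}; see also \cite[Section~2]{EY}), one has $\Delta=\cos\Theta$, where $\Theta$ maps the upper half-plane conformally onto a comb, that is, a vertical half-strip, quadrant or half-plane with base on $\R$ and vertical slits based at multiples of $\pi$.
Thus $\Sigma=\Delta^{-1}([-1,1])$ is a locally finite union of compact real intervals with disjoint interiors, the \emph{bands}, and $\Delta$ maps each band bijectively onto $[-1,1]$.
We number the positive bands $B_1,B_2,\dots$ and the negative ones $B_{-1},B_{-2},\dots$ away from zero, and call the index set $\inds$.
The \emph{gap} $\Gamma_i$ is the closed interval that joins $B_i$ to the next band further from zero.
If there is no such band, then $\Gamma_i$ joins $B_i$ to $\pm\infty$, contains this point, and is called \emph{outermost}.
Let $\inds_\circ$ be the set of indices of the \emph{open} gaps, those which are not a single point.
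As in \cite{EK}, we set
\[
 \To=\prod_{i\in\inds}\To_i,\qquad \To_i=\{(z,\zeta)\in\Gamma_i\times\R \mid \zeta^2=\Delta(z)^2-1\},
\]
where for an outermost gap $\To_i$ is the one-point compactification of its finite part.
Then $\To_i$ is a circle for $i\in\inds_\circ$ and a point otherwise, and $\To$ carries the product topology.
For constant $\Delta$, we let $\To$ be a point.

On $\Omega=\C\setminus\Sigma$, let $R=\sqrt{\Delta^2-1}$ be the analytic branch for which $\Lambda=\Delta+R$ has modulus greater than one.
The \emph{Lyapunov exponent}
\[
 L(z)=\log|\Lambda(z)|=\frac1\pi\int_{-1}^1\log|2\Delta(z)-2w|\,\frac{dw}{\sqrt{1-w^2}}
\]
is continuous, symmetric and subharmonic on $\C$, vanishes on $\Sigma$, and is positive and harmonic on $\Omega$, with $L(0)=\ell/2$.
Its Riesz measure $n$ has no atoms and gives mass one to each band.
Since $\log|\Delta|\le L$, Krein's theorem shows that $\Delta$ is of Cartwright class \cite[Lectures~16 and~17]{Le}.
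As $r\to\infty$, we therefore have
\begin{equation}\label{eqnL}
 L^\ast(r):=\max_{[-r,r]}L=o(r),\qquad \lim\frac{L(\I r)}{r}\in[0,\infty),\qquad \log r=O(L(\I r)).
\end{equation}

Next we pass to a canonical system; related transformations are used in \cite{Ec,EKs}.
Put $\alpha=u+u'$, and note that $u\mapsto\alpha$ is a bijection between real periodic functions in $H^1_{\mathrm{loc}}$ and in $L^2_{\mathrm{loc}}$.
For $z\neq0$, equation \eqref{eqnQD} says that the vector $Y=(f,\,z^{-1}(f^{[1]}+f/2)-uf)^\top$ solves
\begin{equation}\label{eqnSys}
 dY=\begin{pmatrix}z\alpha-\frac12&z\\-z\alpha^2&\frac12-z\alpha\end{pmatrix}Y\,dx-\begin{pmatrix}0&0\\z&0\end{pmatrix}Y\,d\dip .
\end{equation}
The \emph{monodromy matrix} $M(z)$ is the transfer matrix of this system across $[0,\ell)$.
It is entire with $\tr M=2\Delta$ and $M_{12}(z)=zs(z,\ell)$, and $M_{22}(z)=s^{[1]}(z,\ell)$ whenever $s(z,\ell)=0$.

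It is convenient to allow mass at both endpoints.
By \emph{coefficients} we mean a real $\alpha\in L^2(0,\ell)$ together with a finite non-negative measure $\dip$ on $[0,\ell]$, and their transfer matrix is taken across $[0,\ell]$.
Pairs in $\D$ correspond bijectively to coefficients with $\dip(\{\ell\})=0$.
An atom of mass $\delta$ has the transfer matrix
\[
 K_\delta(z)=\begin{pmatrix}1&0\\-\delta z&1\end{pmatrix},
\]
so moving the mass $\delta$ from $0$ to $\ell$ replaces $M$ with $K_\delta MK_\delta^{-1}$.
We will repeatedly use that conjugation by a lower triangular matrix with unit diagonal changes neither the trace, nor $M_{12}$, nor the diagonal entries at the zeros of $M_{12}$.

A \emph{parametrization} of given coefficients consists of a non-decreasing absolutely continuous map $y$ from a compact interval onto $[0,\ell]$ and real integrable functions $a$ and $b\ge0$ with $a^2\le by_\xi$ such that
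\begin{equation}\label{eqnPush}
 y_\#(a\,d\xi)=\alpha\,dx,\qquad y_\#(b\,d\xi)=\alpha^2dx+\dip .
\end{equation}
By a change of variables, \eqref{eqnSys} then has the same transfer matrix as
\begin{equation}\label{eqnA}
 Y_\xi=AY,\qquad A=\begin{pmatrix}za-\frac12y_\xi&zy_\xi\\-zb&\frac12y_\xi-za\end{pmatrix}.
\end{equation}
The vector $\hat Y=(\E^{y/2}Y_1,\E^{-y/2}Y_2)^\top$ solves the canonical system
\begin{equation}\label{eqnCS}
 \hat Y_\xi=z\begin{pmatrix}0&1\\-1&0\end{pmatrix}H\hat Y,\qquad H=\begin{pmatrix}\E^{-y}b&a\\a&\E^yy_\xi\end{pmatrix}\ge0,
\end{equation}
and consequently
\begin{equation}\label{eqnLagr}
 \partial_\xi\im(Y_2Y_1^\ast)=-\im z\;\hat Y^\ast H\hat Y .
\end{equation}
We call a real entire matrix function with determinant one \emph{monotone} if, for $\im z>0$, applying it to a vector $Y\in\C^2$ never increases $\im(Y_2Y_1^\ast)$.
De Branges' theorem (\cite{dB}; see also \cite[Chapter~5]{Re}) states that every monotone function $W$ with $W(0)=I$ is the transfer matrix of exactly one canonical system on an interval $[0,\Xi]$ with real $H\ge0$ and $\tr H=1$.

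\begin{lemma}\label{lemdB}
A matrix function $M$ is the transfer matrix of some coefficients if and only if it is monotone, $M(0)=\diag(\E^{-\ell/2},\E^{\ell/2})$ and $\dot M_{12}(0)=2\sinh(\ell/2)$.
The coefficients are uniquely determined by $M$.
\end{lemma}

\begin{proof}
Any coefficients have exactly one parametrization on an interval $[0,\Xi]$ with $\tr H=1$.
It is obtained by taking for $\xi$ the distribution function of $\E^xdx+\E^{-x}(\alpha^2dx+\dip)$ and stretching each atom into an interval on which $H=\diag(1,0)$.
Here $\int H_{22}=\E^\ell-1$.
Conversely, given a real $H\ge0$ with $\tr H=1$ and $\int H_{22}=\E^\ell-1$, define $y$ by $\E^{y(\xi)}=1+\int_0^\xi H_{22}$ and put $a=H_{12}$, $b=\E^yH_{11}$.
The Cauchy--Schwarz inequality gives $|y_\#(a\,d\xi)(B)|^2\le|B|\,y_\#(b\,d\xi)(B)$ for Borel sets $B$, so \eqref{eqnPush} defines coefficients.
The transfer matrix of \eqref{eqnCS} is $W=\diag(\E^{\ell/2},\E^{-\ell/2})M$, and $\dot W_{12}(0)=\int H_{22}$.
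The claim now follows from \eqref{eqnLagr} and de Branges' theorem.
\end{proof}

\begin{lemma}\label{lemCont}
If $(u_j,\mu_j)\to(u,\mu)$ in $\D$, then a subsequence of the monodromy matrices $M_j$ converges locally uniformly to $K_\delta MK_\delta^{-1}$ for some $\delta\ge0$.
\end{lemma}

\begin{proof}
Take the parametrizations with $\tr H_j=1$ on $[0,\Xi_j]$, and extend $H_j$ by zero.
The lengths $\Xi_j$ are bounded.
Along a subsequence, $\Xi_j\to\Xi$ and $H_j$ converges weak$^\ast$ in $L^\infty$ to some $H\ge0$ with $\tr H=1$ on $[0,\Xi]$.
Then $y_j$ converges uniformly, the measures in \eqref{eqnPush} converge weak$^\ast$ on $[0,\ell]$, and the transfer matrices converge locally uniformly, as one sees term by term in the Picard series.
On the other hand, $\alpha_j\to\alpha$ weakly in $L^2$, and on $\R/\ell\Z$ the measures
$\alpha_j^2dx+\dip_j=\mu_j+2u_ju_j'dx$ converge to $\alpha^2dx+\dip$.
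Hence the coefficients given by $H$ are those of $(u,\mu)$, except that some mass may have moved from $0$ to $\ell$.
\end{proof}

\section{Dirichlet spectrum}\label{secDir}

Let $\Delta$ be admissible and not constant, and let $(u,\mu)\in\Iso(\Delta)$.
By \cite[Sections~2 and~3]{EKN}, the function $s(\cdot,\ell)$ is real and of Cartwright class.
Its zeros are simple and lie in the gaps.
An outermost gap contains at most one of them, and any other gap exactly one.
Let $\kappa_i$ be the zero in $\Gamma_i$, or the infinite endpoint of $\Gamma_i$ if there is none.
The \emph{Dirichlet divisors} $\hat\kappa\in\To$ are given by
\[
 \hat\kappa_i=(\kappa_i,\zeta_i),\qquad \zeta_i=\Delta(\kappa_i)-M_{22}(\kappa_i),
\]
with $\hat\kappa_i$ the point at infinity of $\To_i$ when $\kappa_i$ is infinite.

For an arbitrary $\hat\kappa\in\To$, we define
\begin{equation}\label{eqnProd}
 \varsigma(z)=2\sinh(\ell/2)\lim_{r\to\infty}\prod_{B_i\subset[-r,r]}\Bigl(1-\frac z{\kappa_i}\Bigr),\qquad N(z)=\frac{z\varsigma(z)}{2R(z)}.
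\end{equation}

\begin{lemma}\label{lemN}
The product in \eqref{eqnProd} converges locally uniformly, and $z\varsigma/(\Delta-w)$ is a Herglotz--Nevanlinna function for each $w\in[-1,1]$.
So is $N$, and
\begin{equation}\label{eqnN}
 \frac{N(z)}{z^2}=\frac1z+\int_\Sigma\frac{d\sigma(t)}{t-z},\qquad d\sigma(t)=\frac{|N(t+\I0)|}{\pi t^2}\,dt,\qquad \sigma(\Sigma)\le1 .
\end{equation}
If $\hat\kappa$ are the Dirichlet divisors of a pair in $\Iso(\Delta)$, then $M_{12}=z\varsigma$.
\end{lemma}

\begin{proof}
A real function of Cartwright class that does not vanish at zero is a constant multiple of the principal value product over its zeros \cite[Lecture~17]{Le}.
For $|w|<1$, the function $\Delta-w$ has one simple zero $\beta_i$ inside each band and no others.
The points $\beta_i$ strictly interlace with the points $0$ and $\kappa_i$.
Thus $\sum|1/\kappa_i-1/\beta_i|<\infty$, and \eqref{eqnProd} converges.
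Moreover, $z\varsigma/(\Delta-w)$ is a limit of rational functions with interlacing zeros and poles that vanish with positive derivative at zero.
This gives the Herglotz--Nevanlinna property, which passes to $w=\pm1$ in the limit and to $N$ because
\[
 \frac1R=\frac1\pi\int_{-1}^1\frac{dw}{(\Delta-w)\sqrt{1-w^2}}.
\]
The function $N$ is real on $\Omega\cap\R$ and has purely imaginary boundary values on $\Sigma$.
Near a zero $\lambda$ of $\Delta^2-1$ it is $O(|z-\lambda|^{-1/2})$, since $\varsigma$ vanishes at the double zeros.
As $N(0)=0$, its integral representation reads
$N(z)=\tau z+z\int t(t-z)^{-1}d\sigma(t)$ with $\tau\ge0$.
Now $\dot N(0)=1$ gives $\tau+\sigma(\Sigma)=1$ and hence \eqref{eqnN}.
The last claim is the product representation of $s(\cdot,\ell)$.
\end{proof}

Let $M$ be real entire with $\det M=1$, and let $M_{12}$ have only real zeros.
If $\tilde Y=MY$, then
\begin{equation}\label{eqnDN}
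 \begin{pmatrix}Y_2\\-\tilde Y_2\end{pmatrix}=\mathcal N\begin{pmatrix}Y_1\\\tilde Y_1\end{pmatrix},\qquad
 \mathcal N=\frac1{M_{12}}\begin{pmatrix}-M_{11}&1\\1&-M_{22}\end{pmatrix}.
\end{equation}
Hence $M$ is monotone if and only if $\im\mathcal N\ge0$ in the upper half-plane.
In particular, for a monodromy matrix the diagonal entries of $\mathcal N$ are Herglotz--Nevanlinna functions, and $1/M_{12}$ is a difference of two such functions.

\section{Inverse spectral problem}\label{secIP}

\begin{theorem}\label{thmIP}
A function $\Delta$ is the Floquet discriminant of a pair in $\D$ if and only if it is admissible.
In this case, $(u,\mu)\mapsto\hat\kappa$ is a homeomorphism from $\Iso(\Delta)$ onto $\To$.
\end{theorem}

\begin{proof}
Necessity and the case of constant $\Delta$ were noted in Section~\ref{secFl}.
Let $\Delta$ be admissible and not constant.

\emph{Existence.}
Let $\hat\kappa\in\To$.
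By Lemma~\ref{lemN}, we may write
\[
 m(z):=-\frac{2\Delta(z)}{z\varsigma(z)}=\gamma z+\gamma'+\sum_\kappa\gamma_\kappa\Bigl(\frac1{\kappa-z}-\frac\kappa{1+\kappa^2}\Bigr)
\]
with $\gamma\ge0$, $\gamma'\in\R$ and $\gamma_\kappa>0$, where $\kappa$ runs through zero and the finite $\kappa_i$.
Put $d_0=\E^{-\ell/2}$ and $d_{\kappa_i}=\Delta(\kappa_i)+\zeta_i$.
Then $d_\kappa+1/d_\kappa=2\Delta(\kappa)$, so $p_\kappa=d_\kappa/(2\Delta(\kappa))$ lies in $(0,1)$.
Let $m_1$ be the series above with $p_\kappa\gamma_\kappa$ in place of $\gamma_\kappa$, let $m_2=m-m_1$, and set
\[
 M_{12}=z\varsigma,\quad M_{11}=-m_1M_{12},\quad M_{22}=-m_2M_{12},\quad M_{21}=\frac{M_{11}M_{22}-1}{M_{12}}.
\]
We have $M_{11}(\kappa)=d_\kappa$ and $M_{22}(\kappa)=1/d_\kappa$.
Therefore $M$ is real entire with $\det M=1$ and $\tr M=2\Delta$.

By Lemma~\ref{lemN}, both $m\pm2/M_{12}=m(1\mp1/\Delta)$ are Herglotz--Nevanlinna functions.
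They have the same linear term as $m$, because $|\Delta(\I r)|\to\infty$.
Thus $1/M_{12}$ is the sum of its partial fraction series and a real constant.
It follows that $\mathcal N$ in \eqref{eqnDN} is the sum of a real symmetric constant, of $z\diag(0,\gamma)$, and of a partial fraction series with the coefficients
\[
 \frac1{\dot M_{12}(\kappa)}\begin{pmatrix}d_\kappa&-1\\-1&1/d_\kappa\end{pmatrix}.
\]
These matrices have determinant zero and trace $\gamma_\kappa>0$, so $M$ is monotone.
The matrix $M(0)$ is lower triangular with diagonal $(\E^{-\ell/2},\E^{\ell/2})$.
We make it diagonal by conjugating $M$ with a constant real lower triangular matrix with unit diagonal, which preserves monotonicity.
Lemma~\ref{lemdB} now provides coefficients.
After moving their mass at $\ell$ to $0$, we obtain a pair in $\Iso(\Delta)$ with Dirichlet divisors $\hat\kappa$.

\emph{Uniqueness.}
Let $M$ and $\tilde M$ belong to two pairs in $\Iso(\Delta)$ with the same Dirichlet divisors.
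Then $M_{12}=\tilde M_{12}$ by Lemma~\ref{lemN}.
The meromorphic Herglotz--Nevanlinna functions $-M_{11}/M_{12}$ and $-\tilde M_{11}/M_{12}$ have the same poles and residues, so they differ by a real linear function.
Since traces and determinants agree, $\tilde M$ is conjugate to $M$ by a lower triangular matrix with unit diagonal whose remaining entry is real and linear in $z$.
This entry vanishes at zero, as $M(0)=\tilde M(0)$ is diagonal with distinct entries.
Interchanging the pairs if necessary, we get $K_\delta M=\tilde MK_\delta$ with $\delta\ge0$.
The left-hand side is the transfer matrix of coefficients with mass $\delta$ at $\ell$, and the right-hand side is that of coefficients without mass at $\ell$.
By Lemma~\ref{lemdB}, we have $\delta=0$ and the pairs coincide.

\emph{Continuity.}
The set $\Iso(\Delta)$ is closed by Lemma~\ref{lemCont}, and hence compact by \eqref{eqnTrace}.
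The same lemma and Hurwitz's theorem show that each $\hat\kappa_i$ depends continuously on the pair.
A continuous bijection from a compact space onto a Hausdorff space is a homeomorphism.
\end{proof}

\section{Green's functions}\label{secG}

From now on, $\Delta$ is admissible and not constant.
Let $\Ha_r$ be the set of real, continuous and symmetric functions on $D_{4r}$ that vanish on $\Sigma$ and are harmonic off $\Sigma$.
For such a function, $|w|$ is subharmonic.
If $w\ge0$ is symmetric and merely harmonic in the upper half of $D_{4r}$, then
\begin{equation}\label{eqnMean}
 \mean{w}_{3r}\le Cw(\I r).
\end{equation}
Indeed, the conformal map from this half-disc onto the unit disc that sends $\I r$ to zero has a derivative of size $1/r$ on the upper half of $D_{3r}$, and the mean value property applies.
In particular, $\mean{L}_r$ and $\max_{|z|\le r}L(z)$ are at most $CL(\I r)$.
Here and below, Harnack's inequality lets us change $r$ in such expressions by a fixed factor.

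The next lemma is a form of the boundary Harnack principle for Denjoy domains; compare \cite{An,Be}.
We include its short proof.

\begin{lemma}\label{lemBHP}
There are absolute constants $C,\beta>0$ such that the following holds for all $r>0$ and $w\in\Ha_r$.
\begin{enumerate}
\item If $w\ge0$, then $\sup_{D_r\cap\Omega}w/L\le C\inf_{D_r\cap\Omega}w/L$.
\item For $z\in D_r\cap\Omega$, one has
\[
 \Bigl|\frac{w(z)}{L(z)}\Bigr|\le C\frac{\mean{w}_{3r}}{L(\I r)},\qquad
 \Bigl|\frac{w(z)}{L(z)}-\frac{w(0)}{L(0)}\Bigr|\le C\Bigl(\frac{|z|}r\Bigr)^{\beta}\frac{\mean{w}_{3r}}{L(\I r)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_1,w_2\in\Ha_r$ with $w_2\ge0$ and $w_2(\I r)=1$.
By subharmonicity, $J=\sup_{D_{2r}}|w_1|$ is at most $C\mean{w_1}_{3r}$.
Fix $z_0\in D_r$, let $B$ be the disc of radius $r$ about $x_0=\re z_0$, and put $q(z)=r^{-2}\re\,(z-x_0)^2$.
On $\partial B$ we have $q\ge1/2$ where $|\im z|\le r/2$.
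Elsewhere on $\partial B$ we have $q\ge-1$ and, by Harnack's inequality, $w_2\ge c>0$.
Also $q\ge0$ on $\Sigma$.
The maximum principle in $B\setminus\Sigma$ gives $|w_1|\le2Jq+3Jw_2/c$.
Since $q(z_0)\le0$, we conclude that
\[
 |w_1(z_0)|\le C\mean{w_1}_{3r}\,w_2(z_0).
\]
With $w_2=L/L(\I r)$, this is the first bound in (ii).
For (i), we may assume that $w(\I r)>0$.
We use the estimate also with the roles of $w$ and $L$ interchanged, and apply \eqref{eqnMean}.
Finally, let $4t\le r$, and let $c_-$ and $c_+$ be the infimum and supremum of $w/L$ on $D_{4t}\cap\Omega$.
Applying (i) to $w-c_-L$ and $c_+L-w$ shows that the oscillation of $w/L$ on $D_t\cap\Omega$ is at most $\frac{C-1}{C+1}(c_+-c_-)$.
Iteration yields the second bound in (ii).
\end{proof}

Letting $r\to\infty$ in the last bound gives a Liouville theorem.

\begin{corollary}\label{corLiou}
If $w$ belongs to $\Ha_r$ for all $r>0$ and $\mean{w}_r=O(L(\I r)\log r)$, then $w$ is a constant multiple of $L$.
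\end{corollary}

Let $G(z,\kappa)$ be the Green's function of $\Omega$, with singularity $-\log|z-\kappa|$, extended by zero when one of its arguments lies in $\Sigma$.
All points of $\Sigma$ are regular, so $G(\cdot,\kappa)$ is continuous away from $\kappa$.
For real $\kappa\ne0$, we define
\[
 G_0(z,\kappa)=G(z,\kappa)-\frac{G(0,\kappa)}{L(0)}L(z),
\]
and we set $G_0(z,\pm\infty)=0$.
Given $\hat\kappa\in\To$, define signs $\varepsilon_i$ by $\zeta_i=\varepsilon_iR(\kappa_i)$ if $\kappa_i\in\Omega$ and by $\varepsilon_i=1$ otherwise.
The \emph{potential} of $\hat\kappa$ is
\[
 S(z)=\sum_{i\in\inds}\varepsilon_iG_0(z,\kappa_i).
\]

\begin{proposition}\label{propS}
There is a constant $C$, independent of $\hat\kappa$, such that
\begin{equation}\label{eqnTail}
 \sum_{|\kappa_i|>4r}|G_0(z,\kappa_i)|\le C\Bigl(\frac{|z|}r\Bigr)^\beta L(z),\qquad z\in D_r,\ r>0.
\end{equation}
Thus $S$ is symmetric, vanishes at zero and on $\Sigma$, and is continuous on $\C$ and harmonic on $\Omega$ apart from the singularities $-\varepsilon_i\log|z-\kappa_i|$ at the points $\kappa_i\in\Omega$.
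Moreover, there are real numbers $c(r)=O(\log r)$ such that, as $r\to\infty$,
\begin{equation}\label{eqnSas}
 \mean{S-c(r)L}_r=O(L(\I r))\qquad\text{and}\qquad\mean{S-c(r)L}_r=o(r).
\end{equation}
\end{proposition}

\begin{proof}
The function $w=G(\cdot,4\I r)+G(\cdot,-4\I r)$ belongs to $\Ha_r$.
Its Riesz measure on $\Sigma$ is a sum of two harmonic measures and has mass at most two.
Let $\gamma$ be the infimum of $w/L$ on $D_r\cap\Omega$.
Then $w-\gamma L$ is non-negative and hence subharmonic on $D_r$, so $\gamma\,n([-r,r])\le2$.
Lemma~\ref{lemBHP}~(i) gives $G(4\I r,\kappa)\le C\gamma L^\ast(r)$ for $\kappa\in[-r,r]$.
If $|\kappa_i|\le r$, then $B_i\subset[-r,r]$, so there are at most $n([-r,r])$ such indices.
Replacing $r$ with $8r$ and using Harnack's inequality, we obtain
\begin{equation}\label{eqnNear}
 \sum_{|\kappa_i|\le8r}G(\I r,\kappa_i)\le CL^\ast(8r)=C\eta(r)L(\I r),\qquad \eta(r):=\frac{L^\ast(8r)}{L(\I r)}.
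\end{equation}
Note that $\eta$ is bounded.

If $4r<|\kappa_i|\le8r$, then $G(\cdot,\kappa_i)\in\Ha_r$.
Summing over these indices, Lemma~\ref{lemBHP}~(ii), \eqref{eqnMean} and \eqref{eqnNear} give
\begin{equation}\label{eqnShell}
 \sum G(0,\kappa_i)\le C,\qquad \sum|G_0(z,\kappa_i)|\le C\eta(r)\Bigl(\frac{|z|}r\Bigr)^\beta L(z),\quad z\in D_r .
\end{equation}
Using the second bound with $2^jr$ in place of $r$ for all $j\ge0$ proves \eqref{eqnTail}.
Put
\[
 c(r)=-\frac1{L(0)}\sum_{|\kappa_i|\le4r}\varepsilon_iG(0,\kappa_i),
\]
which is $O(\log r)$ by the first bound.
We estimate the terms of $S-c(r)L$ with $|\kappa_i|\le4r$ by \eqref{eqnMean} and \eqref{eqnNear}, and the others by \eqref{eqnShell}.
This gives
\[
 \mean{S-c(r)L}_r\le CL(\I r)\sum_{j\ge0}2^{-j\beta}\eta(2^jr)=O(L(\I r)).
\]
If $L(\I r)=o(r)$, we are done.
Otherwise, \eqref{eqnL} shows that $\eta(r)\to0$ and $L(\I r)=O(r)$, so the bound is again $o(r)$.
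\end{proof}

\section{Abel map}\label{secAbel}

For $k\in\inds_\circ$, let $\Sigma_k$ be the union of the $|k|$ bands between zero and $\Gamma_k$.
Let $\varpi_k(\kappa)$ be the harmonic measure of $\Sigma_k$ in $\Omega$ at $\kappa$, extended to $\Sigma$ as the indicator function of $\Sigma_k$.
We define
\[
 \phi_k(\kappa)=\varpi_k(\kappa)-\frac{2|k|}\ell G(0,\kappa),\qquad\phi_k(\pm\infty)=0,
\]
and the \emph{angles}
\begin{equation}\label{eqnTheta}
 \theta_k(\hat\kappa)=\pi\sum_{i\in\inds}\varepsilon_i\phi_k(\kappa_i)\pmod{2\pi},\qquad k\in\inds_\circ .
\end{equation}

Let $C_k\subset\Omega$ be a circle that encloses $\Sigma_k$, but neither zero nor any other point of $\Sigma$, and that avoids the points $\kappa_i$ under consideration.
Denote by $\Phi_k(w)$ the outward flux of $\nabla w$ through $C_k$, and by $\chi_k$ the indicator function of the interior of $C_k$.
The Riesz measure of $G(\cdot,\kappa)$ is the harmonic measure at $\kappa$ minus the unit mass at $\kappa$.
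Therefore
\begin{equation}\label{eqnFlux}
 \Phi_k(L)=2\pi|k|,\qquad\Phi_k(G_0(\cdot,\kappa))=2\pi\bigl(\phi_k(\kappa)-\chi_k(\kappa)\bigr),
\end{equation}
where the second identity holds trivially for $\kappa\in\Sigma\cup\{\pm\infty\}$.
By \eqref{eqnTail} and the interior gradient estimate for harmonic functions,
$\sum_{|\kappa_i|>4r}|\phi_k(\kappa_i)|=O(r^{-\beta})$ uniformly on $\To$.
Hence the series in \eqref{eqnTheta} converges uniformly, and $\phi_k$ is continuous at the infinite end of an outermost gap.
At the endpoints of the gaps, $\phi_k$ is zero or one.
So each term in \eqref{eqnTheta} is a continuous map from $\To_i$ to $\R/2\pi\Z$, and $\theta_k$ is continuous on $\To$.

We mark the quantities that belong to a second point of $\To$ with a tilde.
From \eqref{eqnFlux} we get
\[
 \tfrac12\Phi_k(\log|\varsigma|\pm S)=\pi\sum_{i}(1\mp\varepsilon_i)\chi_k(\kappa_i)\pm\pi\sum_i\varepsilon_i\phi_k(\kappa_i)\equiv\pm\theta_k\pmod{2\pi}.
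\]
Since $z/R$ is single-valued on $\Omega$, it follows that
\begin{equation}\label{eqnChar}
 \tfrac12\Phi_k\bigl(\log|N\tilde N|\pm(\tilde S-S)\bigr)\equiv\pm(\tilde\theta_k-\theta_k)\pmod{2\pi}.
\end{equation}

We will need the following estimate \cite[Theorem~III.68]{Ts}.
Let $Z$ be a non-constant entire function and let $O$ be a component of $\{|Z|>1\}$.
Let $\vartheta(t)$ be the angular measure of $O\cap\{|z|=t\}$, with the convention that $\vartheta(t)=\infty$ if $O$ contains the whole circle.
Then, for some $r_0$ and $C$ and all large $r$,
\begin{equation}\label{eqnTsuji}
 \log\log\max_{|z|=r}|Z(z)|\ge\pi\int_{r_0}^{r/2}\frac{dt}{t\,\vartheta(t)}-C .
\end{equation}

\begin{lemma}\label{lemDich}
Let $v=\tilde S-S$ be the difference of two potentials, and let $Z_+$ and $Z_-$ be entire functions with
\begin{equation}\label{eqnZ}
 |Z_\pm(z)|\le\frac2{|\im z|}\bigl(1+\E^{\pm v(z)/2}\bigr),\qquad z\in\C\setminus\R .
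\end{equation}
Then both have finite order, and at least one of them is constant.
\end{lemma}

\begin{proof}
Proposition~\ref{propS} provides numbers $c(r)=O(\log r)$ with $\mean{v-c(r)L}_r=o(r)$.
In particular, $\mean v_r=O(r\log r)$.
As $\log^+|Z_\pm|$ is subharmonic, \eqref{eqnZ} gives
\begin{equation}\label{eqnZgr}
 \max_{|z|=r}\log^+|Z_\pm(z)|\le C\mean{\log^+|Z_\pm|}_{2r}\le C(1+\mean v_{2r}),\qquad r\ge1,
\end{equation}
so the orders are finite.

Suppose that neither function is constant, and choose components $O_\pm$ of the sets $\{|Z_\pm|>1\}$.
They are unbounded, and by \eqref{eqnZ},
\begin{equation}\label{eqnTract}
 O_\pm\subset\{\pm v>0\}\cup\{|\im z|<4\}.
\end{equation}
Put $q(t)=\pi/\vartheta_+(t)+\pi/\vartheta_-(t)$.
The sets $O_+$ and $O_-$ overlap only in a strip.
Hence, for large $t$, either $\vartheta_+(t)+\vartheta_-(t)\le2\pi+C/t$, or one of the two angles is infinite and the other is at most $C/t$.
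In both cases $q(t)\ge2-C/t$.
Adding the two estimates \eqref{eqnTsuji} and using \eqref{eqnZgr}, we find
\begin{equation}\label{eqnq}
 2\log r-C\le\int_{r_0}^{r/2}q(t)\frac{dt}t\le2\log(1+\mean v_{2r})+C .
\end{equation}
Thus $\mean v_r\ge c_1r$ for some $c_1>0$ and all large $r$.
Since $\mean L_r\le CL(\I r)$, this forces $|c(r)|L(\I r)\ge c_2r$ for some $c_2>0$ and all large $r$.

Fix $\delta>0$.
By Harnack's inequality, $|c(r)|L\ge c_\delta r$ on the part of $D_r$ where $|\im z|\ge\delta r$, with some $c_\delta>0$.
By Chebyshev's inequality, the subset of this part on which $c(r)v\le0$ has area $o(r^2)$.
As $\delta$ is arbitrary, the set $\{c(r)v\le0\}\cap D_r$ has area $o(r^2)$.
In view of \eqref{eqnTract}, the smaller of the areas of $O_+\cap D_r$ and $O_-\cap D_r$ is $o(r^2)$.
The corresponding angle is therefore $o(1)$ on at least half of the interval $[r/2,r]$, so that $\int_{r/2}^rq(t)\,dt/t\to\infty$.
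Then the integral in \eqref{eqnq} grows faster than any multiple of $\log r$, which contradicts $\mean v_r=O(r\log r)$.
\end{proof}

\begin{theorem}\label{thmAbel}
The Abel map $\theta=(\theta_k)_{k\in\inds_\circ}$ is a homeomorphism from $\To$ onto $(\R/2\pi\Z)^{\inds_\circ}$.
\end{theorem}

\begin{proof}
The map is continuous and $\To$ is compact, so it suffices to prove bijectivity.

\emph{Surjectivity.}
The function $\phi_k$ takes the values one and zero at the two ends of $\Gamma_k$, and equal values at the two ends of every other gap.
Thus the $i$-th term in \eqref{eqnTheta} has degree $\pm1$ on $\To_i$ if $i=k$, and degree zero otherwise.
Let $\mathcal K\subset\inds_\circ$ be finite and freeze the components $\hat\kappa_i$ with $i\notin\mathcal K$.
Then $(\theta_k)_{k\in\mathcal K}$ is a map of degree $\pm1$ between tori of the same dimension, and hence onto.
So the range of $\theta$ is dense, and it is also compact.

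\emph{Injectivity.}
Suppose that two points of $\To$ have the same angles, and put $v=\tilde S-S$.
The functions $\frac12\log|N\tilde N|\pm\frac12v$ are harmonic on $\Omega$, except for logarithmic singularities with non-negative integer coefficients at zero and at the points $\kappa_i$ and $\tilde\kappa_i$.
By \eqref{eqnChar}, their fluxes through the circles $C_k$ lie in $2\pi\Z$.
These circles generate the homology of $\Omega$.
Hence there are analytic functions $F_\pm$ on $\Omega$ with
\[
 |F_\pm|=|N\tilde N|^{1/2}\E^{\pm v/2},\qquad F_\pm(z)=z+O(z^2)\quad\text{as }z\to0,
\]
where we have used that $v(0)=0$.
The normalization implies $F_\pm(z^\ast)=F_\pm(z)^\ast$ and $F_+F_-=N\tilde N$.
Since $v$ vanishes on $\Sigma$, the reflection principle shows that $F_\pm$ continues analytically from above across the interior of each band, where its modulus is $|N\tilde N|^{1/2}$.
Near a zero $\lambda$ of $\Delta^2-1$, it is $O(|z-\lambda|^{-1/2})$.

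Define real measures on $\Sigma$ and real numbers by
\[
 d\sigma_\pm(t)=\frac{\im F_\pm(t+\I0)}{\pi t^2}\,dt,\qquad \tau_\pm=1-\sigma_\pm(\Sigma).
\]
With the measures from \eqref{eqnN}, let $\tau=1-\sigma(\Sigma)$ and $\tilde\tau=1-\tilde\sigma(\Sigma)$.
Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eqnCSI}
 \sigma_\pm(\Sigma)\le|\sigma_\pm|(\Sigma)\le\sqrt{(1-\tau)(1-\tilde\tau)}\le1-\sqrt{\tau\tilde\tau}.
\end{equation}
By Cauchy's formula, the functions
\[
 Z_\pm(z)=\frac{F_\pm(z)}{z^2}-\frac1z-\int_\Sigma\frac{d\sigma_\pm(t)}{t-z}
\]
are entire.
They satisfy \eqref{eqnZ}, because \eqref{eqnN} bounds $|N(z)/z^2|$ and $|\tilde N(z)/z^2|$ by $2/|\im z|$.
By Lemma~\ref{lemDich}, one of them is constant, and by symmetry we may assume that it is $Z_+$.
As $z\to\infty$ in any sector, we have
\[
 \frac{F_\pm(z)}z=zZ_\pm(z)+\tau_\pm+o(1),\qquad\frac{F_+(z)}z\,\frac{F_-(z)}z\to\tau\tilde\tau .
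\]

We know from \eqref{eqnCSI} that $\tau_\pm\ge\sqrt{\tau\tilde\tau}$.
Assume that both inequalities are strict.
In every sector, $|F_+/z|$ tends to $\tau_+$ or to infinity, and so $\limsup|F_-/z|\le\sqrt{\tau\tilde\tau}$.
Thus $Z_-$ tends to zero in every sector.
As it has finite order, the Phragm\'en--Lindel\"of principle in narrow angles about the real axis shows that it is bounded, and hence zero.
But then $\tau_-\le\sqrt{\tau\tilde\tau}$, a contradiction.

So equality holds throughout \eqref{eqnCSI} for one choice of the sign; let $F$ be the corresponding function.
Equality in the last step gives $\tau=\tilde\tau$, and equality in the middle step then gives $\sigma=\tilde\sigma$.
Hence $N=\tilde N$ by \eqref{eqnN}, so that $\kappa_i=\tilde\kappa_i$ for all $i$.
Moreover, the boundary values from above satisfy $\im F=|F|=|N|=\im N$ almost everywhere on $\Sigma$.
This implies $F=N$ and thus $v=0$.
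Comparing the singularities of $S$ and $\tilde S$ finally gives $\varepsilon_i=\tilde\varepsilon_i$ for all $i$.
\end{proof}

\section{Conservative flow}\label{secFlow}

We recall the construction of conservative solutions from \cite{GHR}; see also \cite{HR}.
It is written there for period one and positive times.
It carries over to any period, and negative times are covered by the symmetry $(u,t)\mapsto(-u,-t)$.
For every initial pair in $\D$, there are functions $y$, $U$, $h$ of $(\xi,t)\in\R^2$ with the following properties.
The functions $y-\ell\xi$, $U$ and $h$ have period one in $\xi$, and they are continuously differentiable in $t$ with values in $W^{1,1}$, $W^{1,1}$ and $L^1$ respectively.
They satisfy $y_\xi\ge0$, $h\ge0$, $y_\xi h\ge y_\xi^2U^2+U_\xi^2$ and
\begin{equation}\label{eqnLagSys}
 y_t=U,\qquad U_t=-Q,\qquad h_t=(U^3-2PU)_\xi .
\end{equation}
Here $P$ and $Q$ are periodic in $\xi$, continuous in $t$ with values in $W^{1,1}$, and solve
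\begin{equation}\label{eqnPQ}
 P_\xi=Qy_\xi,\qquad Q_\xi=Py_\xi-\tfrac12(U^2y_\xi+h).
\end{equation}
The \emph{conservative solution} $(u(t),\mu(t))\in\D$ is given by $u(y(\xi,t),t)=U(\xi,t)$ and $\mu(t)=y(\cdot,t)_\#(h\,d\xi)$, and it equals the initial pair at $t=0$.
The measure $\mu(t)$ is absolutely continuous for almost all $t$.
Let $\rho\ge0$ be the square root of the density of the absolutely continuous part of $\dip$.
Then $(u,\rho)$ is a weak solution of the two-component Camassa--Holm system, and $u$ is a weak solution of \eqref{eqnCH} if $\rho$ vanishes initially.

We fix such a solution whose initial pair has the Floquet discriminant $\Delta$ and the monodromy matrix $M$.
We also fix $x,t\in\R$, and use a tilde for the quantities that belong to the pair at time $t$ translated by $x$, so that $\tilde u=u(\cdot+x,t)$.
The proof of the next lemma uses a Lax pair in Lagrangian variables, as was done on the line by Eckhardt and Grunert \cite{EG}.

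\begin{lemma}\label{lemT}
There is a matrix function $T$, analytic on $\C\setminus\{0\}$ and real on $\R\setminus\{0\}$, with $\det T=1$ and $\tilde M=TMT^{-1}$, that has the following properties.
\begin{enumerate}
\item The integral of $\log\|T\|$ over $D_r\setminus D_1$ is $O(r^2L(\I r))$ as $r\to\infty$.
\item For small $z\ne0$, let $(1,m(z))^\top$ be the eigenvector of $M(z)$ for the eigenvalue $1/\Lambda(z)$. Then
\[
 T_{11}(z)+T_{12}(z)m(z)=\exp\Bigl(\frac t{4z}-\frac x2+O(z)\Bigr),\qquad z\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=Uy_\xi+U_\xi$, $b=h+2UU_\xi$ and $B=P+Q-U^2/2$.
At each time, $y$, $a$ and $b$ satisfy \eqref{eqnPush} and $a^2\le by_\xi$.
Equations \eqref{eqnLagSys} and \eqref{eqnPQ} give
\[
 B_\xi=By_\xi-\frac b2,\qquad a_t=\frac b2-By_\xi,\qquad b_t=-2(UB)_\xi=Ub-2aB .
\]
Together with $y_{\xi t}=U_\xi$, these identities say that the matrix $A$ in \eqref{eqnA} satisfies
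\[
 A_t=V_\xi+VA-AV,\qquad V=\begin{pmatrix}\frac1{4z}-\frac U2&-\frac12\\B&\frac U2-\frac1{4z}\end{pmatrix}.
\]
Let $\xi_0$ be the smallest point with $y(\xi_0,0)=0$.
Let $X(\xi,s)$ be the solution of $X_\xi=AX$ at time $s$ with $X(\xi_0,s)=I$.
Since $A$ is continuously differentiable in time with values in $L^1$, and $X^{-1}A_sX=(X^{-1}VX)_\xi$, variation of constants gives
\[
 X_s(\xi,s)=V(\xi,s)X(\xi,s)-X(\xi,s)V(\xi_0,s).
\]
Define $T_1$ by $\partial_sT_1(s)=V(\xi_0,s)T_1(s)$ and $T_1(0)=I$.
As $V$ is periodic in $\xi$, the matrix $M^{s}=X(\xi_0+1,s)$ equals $T_1(s)MT_1(s)^{-1}$.
Let $\xi_1$ be the smallest point with $y(\xi_1,t)=x$.
Then $\tilde M$ is the transfer matrix of \eqref{eqnA} across $[\xi_1,\xi_1+1]$ at time $t$.
By periodicity, $T=X(\xi_1,t)T_1(t)$ satisfies $\tilde M=TMT^{-1}$.

For (i), recall that $M_{12}=2RN$ and $|R|\le\E^L$.
The remarks after \eqref{eqnDN}, together with \eqref{eqnHerg} and \eqref{eqnL}, give $\mean{\log\|M\|}_r=O(L(\I r))$.
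For $|z|\ge1$, the matrix $T_1(t)$ and its inverse are bounded, so $\|M^t\|\le C\|M\|$.
If $Y$ solves \eqref{eqnA} at time $t$, then \eqref{eqnLagr} bounds the integral of $|\im z|\,\hat Y^\ast H\hat Y$ over $[\xi_0,\xi_0+1]$ by $\|Y(\xi_0)\|^2+\|Y(\xi_0+1)\|^2$.
Also $\|H\hat Y\|^2\le\tr H\cdot\hat Y^\ast H\hat Y$.
Integrating \eqref{eqnCS} and using the Cauchy--Schwarz inequality, we obtain
\[
 \|X(\xi,t)\|\le C\bigl(1+|z|\,|\im z|^{-1/2}\bigr)\|M^t\|,\qquad\xi\in[\xi_0,\xi_0+1].
\]
Since $X(\xi_1,t)$ is the product of such a matrix and a fixed integer power of $M^t$, this proves (i).

For (ii), note that $M^s(0)=\diag(\E^{-\ell/2},\E^{\ell/2})$.
The eigenvector $(1,m^s)^\top$ of $M^s$ for $1/\Lambda$ therefore satisfies $m^s=M^s_{21}/(1/\Lambda-M^s_{22})=O(z)$, locally uniformly in $s$.
We have $T_1(s)(1,m)^\top=\psi(s)(1,m^s)^\top$ with a scalar $\psi$, and
\[
 \partial_s\psi=\Bigl(\frac1{4z}-\frac{U(\xi_0,s)}2-\frac{m^s}2\Bigr)\psi,\qquad\psi(0)=1.
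\]
As $y_s=U$, this gives $\psi(t)=\exp(t/(4z)-y(\xi_0,t)/2+O(z))$.
It remains to observe that at $z=0$, the matrix $X(\xi_1,t)$ is diagonal with first entry $\exp((y(\xi_0,t)-x)/2)$.
\end{proof}

The function $\phi_k(\kappa)-\frac{2|k|}\ell\log|\kappa|$ is smooth near zero.
We define the \emph{frequencies}
\[
 \nu_k=\frac\pi2\,\frac d{d\kappa}\Bigl(\phi_k(\kappa)-\frac{2|k|}\ell\log|\kappa|\Bigr)\Big|_{\kappa=0},\qquad k\in\inds_\circ,
\]
where $\kappa$ is real. They depend only on $\Delta$.

\begin{theorem}\label{thmFlow}
The conservative flow leaves $\Iso(\Delta)$ invariant.
The angles of the Dirichlet divisors define a homeomorphism from $\Iso(\Delta)$ onto $(\R/2\pi\Z)^{\inds_\circ}$, under which evolving for the time $t$ and translating by $x$ becomes
\begin{equation}\label{eqnLin}
 \theta_k\mapsto\theta_k+\nu_kt-\frac{2\pi|k|}\ell x,\qquad k\in\inds_\circ .
\end{equation}
\end{theorem}

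\begin{proof}
Invariance follows from Lemma~\ref{lemT}, and the homeomorphism from Theorems~\ref{thmIP} and~\ref{thmAbel}.
To prove \eqref{eqnLin}, consider the spectral projections
\[
 \Pi_\pm=\frac12\Bigl(I\pm\frac{M-\Delta I}R\Bigr)
\]
of $M$ for the eigenvalues $\Lambda^{\pm1}$.
The functions $F_\pm=(T\Pi_\pm)_{12}=(\tilde\Pi_\pm T\Pi_\pm)_{12}$ are analytic on $\Omega\setminus\{0\}$.
With $E=(T(M-\Delta I))_{12}$, we have $2F_\pm=T_{12}\pm E/R$.
Multiplying out $\tilde M=TMT^{-1}$ shows that $E^2-R^2T_{12}^2=M_{12}\tilde M_{12}$, that is,
\begin{equation}\label{eqnFF}
 F_+F_-=-N\tilde N .
\end{equation}
We now determine the symmetric function $w=\log|F_+/F_-|$.

If $\kappa_i\in\Omega$ and $\varepsilon_i=\pm1$, then $M(\kappa_i)$ is lower triangular with $M_{22}=\Lambda^{\mp1}$, so the second column of $\Pi_\pm(\kappa_i)$ vanishes.
Similarly, if $\tilde\kappa_i\in\Omega$ and $\tilde\varepsilon_i=\pm1$, then the first row of $\tilde\Pi_\mp(\tilde\kappa_i)$ vanishes.
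Each of these gives a zero of $F_\pm$ or $F_\mp$ respectively, and a double zero if both occur for the same function at the same point.
By \eqref{eqnFF}, there are no other zeros.
Hence $w$ has the same singularities on $\Omega\setminus\{0\}$ as $\tilde S-S$.

Next, $w$ tends to zero at every point of $\Sigma$.
This is clear if $T_{12}\equiv0$.
Otherwise, $E^2/(RT_{12})^2$ is meromorphic near $\Sigma$ and non-positive on $\Sigma$.
So all limit values of $E/(RT_{12})$ on $\Sigma$ are purely imaginary or infinite, and $|F_+/F_-|\to1$.

The second column of $\Pi_\pm$ has the entries $\pm N$ and $\frac12\pm N(M_{22}-M_{11})/(2M_{12})$.
By \eqref{eqnFF}, we also have $\pm w=2\log|F_\pm|-\log|N\tilde N|$.
Thus \eqref{eqnHerg} and Lemma~\ref{lemT}~(i) show that the integral of $|w|$ over $D_r\setminus D_1$ is $O(r^2L(\I r))$.
Near zero, $F_-=-N(T_{11}+T_{12}m)$, and Lemma~\ref{lemT}~(ii) gives
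\[
 w(z)=x-\re\frac t{2z}+O(z).
\]

To remove this singularity, let $G_1(z)=\partial_\kappa G(z,\kappa)|_{\kappa=0}$, with $\kappa$ real.
This function is symmetric, harmonic on $\Omega\setminus\{0\}$, tends to zero on $\Sigma$ and is bounded away from the origin.
Moreover, $\Phi_k(G_1)=2\pi\varpi_k'(0)$ and
\[
 G_1(z)=\re\frac1z+g+O(z),\qquad g=\frac d{d\kappa}\bigl(G(0,\kappa)+\log|\kappa|\bigr)\Big|_{\kappa=0}.
\]
By what we have shown and \eqref{eqnSas}, Corollary~\ref{corLiou} applies to $w-(\tilde S-S)+\frac t2G_1$.
Hence this function equals $\gamma L$ for a constant $\gamma$, and evaluation at zero gives $\gamma=(2x+tg)/\ell$.
Using \eqref{eqnFF} once more, we arrive at
\[
 \log|F_+|=\frac12\bigl(\log|N\tilde N|+\tilde S-S\bigr)-\frac t4G_1+\frac\gamma2L .
\]
The flux of the left-hand side through $C_k$ lies in $2\pi\Z$.
So \eqref{eqnFlux} and \eqref{eqnChar} yield
\[
 \tilde\theta_k-\theta_k\equiv\frac{\pi t}2\Bigl(\varpi_k'(0)-\frac{2|k|}\ell g\Bigr)-\frac{2\pi|k|}\ell x\pmod{2\pi},
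\]
which is \eqref{eqnLin}.
\end{proof}

\begin{remark}
For a single periodic peakon of height $p$ at position $q$, there is one band and one index $k=\pm1$.
The Green's function of an interval gives $\theta_k=2\pi q/\ell$ and $\nu_k=2\pi p/\ell$, so \eqref{eqnLin} reduces to the familiar motion with speed $p$.
\end{remark}

In the final result, function spaces are taken over $\R/\ell\Z$.
A function $f$ with values in a Banach space $\mathcal B$ is \emph{Stepanov almost periodic} with exponent $p$ if $t\mapsto f(t+\cdot)$ is almost periodic, in the sense of Bohr, with values in $L^p((0,1);\mathcal B)$.

\begin{corollary}\label{corAP}
Let $(u,\mu)$ be the conservative solution with any initial pair in $\D$.
\begin{enumerate}
\item The map $t\mapsto u(t)$ is almost periodic in $H^s$ for every $s<1$, and in particular with respect to the uniform norm.
For each continuous periodic $\varphi$, the function $t\mapsto\int_{[0,\ell)}\varphi\,d\mu(t)$ is almost periodic.
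\item The map $t\mapsto(u(t),\rho(t))$ is Stepanov almost periodic in $H^1\times L^2$ with every exponent $p\in[1,\infty)$.
\item If only finitely many gaps are open, as is the case for all multi-peakons, then the solution is quasi-periodic in time.
\end{enumerate}
\end{corollary}

\begin{proof}
We may exclude the zero solution.
A continuous function on a compact abelian group is almost periodic along every one-parameter subgroup and its translates.
So (i) and (iii) follow from Theorem~\ref{thmFlow}, because $\Iso(\Delta)$ is bounded in $H^1$ and $H^1$ embeds compactly into $H^s$.

For (ii), we first show that if $(u_j,\mu_j)\to(u,\mu)$ in $\Iso(\Delta)$ and $\mu$ is absolutely continuous, then $(u_j,\rho_j)\to(u,\rho)$ in $H^1\times L^2$.
By the Krein--de Branges formula for \eqref{eqnCS} (see \cite[Remark~2.7]{EKN}), the exponential type of $s(\cdot,\ell)$ is $\int_0^\ell\rho\,dx$.
By Lemma~\ref{lemN}, this is also the type of $\Delta$, so the integral is constant on $\Iso(\Delta)$.
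Any weak limit point $\bar\rho$ of the $\rho_j$ satisfies $(u^2+u'^2+\bar\rho^2)dx\le\mu$ and hence $\bar\rho\le\rho$.
As the integrals agree, $\bar\rho=\rho$.
Thus $(u_j,\rho_j)$ converges weakly to $(u,\rho)$.
The convergence is strong since
\[
 \|u_j\|_{H^1}^2+\|\rho_j\|_{L^2}^2\le\mu_j([0,\ell))=\mu([0,\ell))=\|u\|_{H^1}^2+\|\rho\|_{L^2}^2 .
\]
Along every solution, $\mu(t)$ is absolutely continuous for almost all $t$.
By Theorem~\ref{thmFlow} and dominated convergence, the map that sends an initial pair in $\Iso(\Delta)$ to $(u,\rho)\in L^p((0,1);H^1\times L^2)$ is therefore continuous.
This gives (ii) in the same way as (i).
\end{proof}

\begin{remark}
The range $s<1$ in (i) is optimal, even for multi-peakons.
If $u(0)=0$ and $\mu(0)$ has a single atom per period, then $\Delta$ is a polynomial and $\rho$ vanishes at all times.
Hence $\|u(t)\|_{H^1}^2$ equals the mass of the atom for almost all $t$, and $u$ is not even continuous in $H^1$ at $t=0$.
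\end{remark}

\end{document}
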